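\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definitions}[theorem]{Definitions}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypotheses}[theorem]{Hypotheses}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IK}{{\mathbb K}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Leq}{\ell_{\mathrm{eq}}}
\newcommand{\Lnf}{\ell_{\mathrm{nf}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\hgt}{ht}

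\begin{document}

\title[The cost of admissible centres]
{The cost of admissible centres\\ in resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 14E15; Secondary 13H15, 14Q20, 32S45}
\keywords{resolution of singularities, blowing-up, multiplicity,
normal flatness, lower bound}

\begin{abstract}
The classical desingularization algorithms blow up smooth centres
on which the multiplicity, or the Hilbert-Samuel function, is constant.
We prove lower bounds for the length of \emph{every} resolution of this
kind, however its centres are chosen. For normal surfaces of degree $d$
in $3$-space, the length can be exponential in $\sqrt d$. For irreducible
varieties given by equations of bounded degree in $n$ variables, the
length of a resolution with normally flat centres can be triply
exponential in $n$. Both results come from one local ``doubling
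principle'', and hold over any field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two questions are studied here: (1) how many blowings-up are needed to
resolve singularities, if the centres have to be admissible in the sense
of Zariski or of Hironaka; (2) whether the known algorithms could be made
efficient by a better choice among the admissible centres.

The theorems of Zariski \cite{Z} and Hironaka \cite{H} use smooth centres
on which a basic measure of singularity is constant. This measure is the
multiplicity or the Hilbert-Samuel function. Bierstone and Milman
\cite[Theorem 1.14]{BM} formulate a principle that extends such an initial
invariant to a canonical algorithm, and they use it to compare their
algorithm \cite{BMinv} with that of Villamayor \cite{V}. The two algorithms
treat the exceptional divisors differently. In an example depending on an
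integer $d$, the first lowers the order after about $2d$ blowings-up, the
second needs at least about $9d$, and a single well chosen blowing-up would
suffice \cite[Example 1.2]{BM}. Bierstone and Milman explain the last
discrepancy by the need to produce global centres from local data.

We show that there is a much larger cost, which comes from the initial
invariant itself. It does not depend on the use of the exceptional divisors,
on canonicity, or on the passage from local to global. In particular, no
algorithm of the classical type has polynomial length, even for surfaces
in $3$-space.

\subsection{Admissible centres}
Let $\IK$ be any field. A \emph{variety} is a reduced scheme of finite type
over $\IK$.

\begin{definitions}
A \emph{resolution of length} $r$ of a variety $X$ is a sequence of
blowings-up
\begin{equation}\label{eq:seq}
X_r \longrightarrow \cdots \longrightarrow X_1 \longrightarrow X_0 = X
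\end{equation}
with regular centres $C_k \subset X_k$, such that $X_r$ is regular. The
centres need not be connected, and we impose no normal crossings condition.

A centre $C_k$ is \emph{equimultiple} if the multiplicity of $X_k$ is
locally constant on $C_k$. It is \emph{normally flat} if all
$\cI_{C_k}^l/\cI_{C_k}^{l+1}$ are flat over $\cO_{C_k}$. We write $\Leq(X)$
for the least length of a resolution with equimultiple centres, and
$\Lnf(X)$ for the least length of one with normally flat centres.
(The value is $\infty$ if there is no such resolution.)
\end{definitions}

A regular centre is normally flat if and only if the Hilbert-Samuel function
is locally constant on it \cite{Ben}. Hence $\Leq(X) \leq \Lnf(X)$. In
characteristic zero both numbers are finite \cite{H}.

An algorithm whose initial invariant is the Hilbert-Samuel function uses at
least $\Lnf(X)$ blowings-up. If $X$ is a hypersurface, then its order is its
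multiplicity and its weak transform is its strict transform. An algorithm for
embedded desingularization or principalization whose initial invariant is
the order therefore uses at least $\Leq(X)$ blowings-up.

\subsection{The lower bounds}
For an integer $m \geq 2$, set
$$
W_m := \{ i :\ 1 \leq i \leq 3m+2,\ 3 \nmid i \}, \qquad
G_m(x,y) := \prod_{i \in W_m} (y^3 + x^i).
$$

\begin{theorem}\label{thm:surface}
Let $d$ be one of the integers $6(m+1)^2+1$, $6(m+1)^2+2$ that is nonzero
in $\IK$. Then
$$
X :\quad G_m(x,y) + t^d \ = \ 0
$$
is a surface of degree $d$ in $\IA^3$ with only isolated singularities, and
$$
\Leq(X) \ \geq \ 2^{m-1}.
$$
\end{theorem}

The next example shows that the exponential cost can be due entirely to
equimultiplicity, rather than to smoothness of the centres.

\begin{example}\label{ex:gap}
The surface $X$ given by $t\,G_m(x,y) = 0$ has an embedded resolution by
$4m+5$ blowings-up with smooth centres lying over its singular locus.
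Nevertheless, $\Leq(X) \geq 2^{m-1}$. See \S\ref{ss:gap}.
\end{example}

We gain one exponential if the number of variables is allowed to grow, and
another if the centres are normally flat. Below, $c$ is an absolute constant.

\begin{theorem}\label{thm:quadrics}
For every $n \geq 3$ there is a surface $X$ in an affine space of dimension
at most $cn$, whose ideal is generated by polynomials of degree at most $2$,
such that
$$
\Leq(X) \ \geq \ 2^{\,2^n/3 \,-\, 3}.
$$
\end{theorem}

\begin{theorem}\label{thm:triple}
For every $n \geq 2$ there is an irreducible variety $X$ in an affine space of
dimension at most $cn$, which is the zero set of polynomials of degree at most
$17$, such that
$$
\Lnf(X) \ \geq \ 2^{\,(2^{2^n} - 4)/3}.
$$
The normalization of $X$ is an affine space.
\end{theorem}

Thus a variety that is resolved by normalization alone can require triply
exponentially many steps in Hironaka's theorem.

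\subsection{Earlier work}
The published estimates that we know of concern particular algorithms. Apart
from \cite[Section 4]{BM}, there are Blanco's bounds for Villamayor's
algorithm in a monomial case \cite{Bl}. There is also the general upper bound
of Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite{BGMW}, which lies in a
Grzegorczyk class whose level grows with the dimension. A bound valid for all
algorithms can be read off from the curve $y^2 = x^d$, but it is only
linear in $d$.

We borrow several ideas. Following exponents through the charts of successive
blowings-up is the method of Hironaka's polyhedra game \cite{Sp}. The proof of
Theorem \ref{thm:quadrics} uses the standard device of doubling a set of roots
by a quadratic substitution; see \cite{HY} for the general subject of Newton
polygons of polynomials with short programs. Theorem \ref{thm:triple} depends
on the construction of Mayr and Meyer \cite{MM}. We pass from an ideal to an
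integral domain by a variant of the Rees-like algebras of McCullough and Peeva
\cite{MP}. We study an ideal through its graded pieces over a ring of
coefficients, as Katzman does in \cite{K}.

\subsection{What is not proved}
Our results are lower bounds only. We do not prove that they are sharp, and we
do not know whether $\Lnf$ is bounded by a tower of exponentials of fixed
height in characteristic zero. The theorems do not apply to smooth centres
that fail to be equimultiple, nor to weighted blowings-up \cite{ATW, McQ}. The
equations in Theorem \ref{thm:triple} define $X$ as a set; we claim no bound
for the degrees of generators of its prime ideal.

The doubling principle is proved in Section 2 and illustrated in Section 3.
Section 4 applies it to the multiplicity, and Section 5 to normal flatness.

\section{The doubling principle}

We follow one point through a resolution, and record its local coordinates by
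three integers. Admissibility leaves at most three choices of centre through
the point. A certain curve has to be blown up about $m$ times, and each time
the preparation that it needs at least doubles one of the integers.

Fix $m \geq 2$, and let $A := \IK[\xi,\eta,\zeta]$. An \emph{axis} means a
coordinate axis of $\Spec A$. We write $\ord_0$ for the order at the origin,
and $\ord_\Lambda$ for the order at the generic point of an axis $\Lambda$.

\subsection{Positions and moves}

\begin{definitions}\label{def:moves}
A \emph{position} is a triple of integers $(j;a,b)$, where $j, b \geq 0$ and
$a \geq 1$. It determines two monomials
\begin{equation}\label{eq:xy}
x \ = \ \xi\zeta^a, \qquad y \ = \ \xi^j \eta\, \zeta^b .
\end{equation}
We call $j$ the \emph{level} of the position, and
$$
\delta \ := \ (j+1)a - b
$$
its \emph{gap}. The position is \emph{active} if $j < m$ and $\delta > 0$.

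There are three \emph{moves}. Each is one chart of a blowing-up of $\Spec A$,
given by a substitution for $(\xi,\eta,\zeta)$. The substitution turns
\eqref{eq:xy} into the monomials of a new position.
$$
\begin{array}{cllll}
\text{move} & \text{centre} & \text{substitution} & \text{new position}
& \text{condition}\\[0.6ex]
\mathrm{(P)} & \text{origin} & (\xi\zeta,\eta\zeta,\zeta) & (j;\,a+1,\,b+j+1)
& \text{none}\\
\mathrm{(L)} & \eta=\zeta=0 & (\xi,\eta\zeta,\zeta) & (j;\,a,\,b+1)
& \delta - 1 \geq 2a/3\\
\mathrm{(C)} & \xi=\eta=0 & (\xi,\xi\eta,\zeta) & (j+1;\,a,\,b)
& \delta \leq a/3
\end{array}
$$
A move from $(j;a,b)$ is \emph{legal} if the condition in the last column
holds.
\end{definitions}

Given a position and an integer $i \geq 1$, let $\fa_i \subset A$ be the ideal
obtained from $(x^i, y^3)$ by removing the greatest common factor of the two
monomials. Its generators are the numerator and the denominator of
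\begin{equation}\label{eq:ratio}
y^3/x^i \ = \ \xi^{3j-i}\,\eta^3\,\zeta^{3b-ia}.
\end{equation}
As an $A$-module, $\fa_i$ is isomorphic to $(x^i,y^3)$. If the position is
active and $i = 3m+1$ or $3m+2$, then
\begin{equation}\label{eq:last}
\fa_i = (\eta^3,\ \xi^{i-3j}\zeta^{ia-3b}), \qquad
i - 3j \geq 4, \quad ia - 3b > 0 .
\end{equation}

\begin{lemma}\label{lem:legal}
In an active position, let $\Lambda$ be an axis such that
$\ord_\Lambda \fa_i = \ord_0 \fa_i$ for all $i \in W_m$. Then $\Lambda$ is the
centre of a legal move.
\end{lemma}

\begin{proof}
The ideals \eqref{eq:last} have order $3$ at the origin and order $0$ along
$\xi = \zeta = 0$. So $\Lambda$ is one of the other two axes.

Suppose that $\Lambda = \{\eta = \zeta = 0\}$, and take $i = 3j+1$. Then
\eqref{eq:ratio} equals $\eta^3/(\xi\zeta^k)$, where $k = 3\delta - 2a$. If
$k \leq 0$, then $\ord_0 \fa_i = 1$ and $\ord_\Lambda \fa_i = 0$. If $k > 0$,
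these orders are $\min(3,k+1)$ and $\min(3,k)$. They are equal only if
$k \geq 3$, which is the condition for (L).

Suppose that $\Lambda = \{\xi = \eta = 0\}$, and take $i = 3j+2$. Then
\eqref{eq:ratio} equals $\eta^3/(\xi^2\zeta^k)$, where $k = 3\delta - a$. If
$k > 0$, then $\ord_0 \fa_i = 3$ and $\ord_\Lambda \fa_i = 2$. Hence
$k \leq 0$, which is the condition for (C).
\end{proof}

\begin{lemma}\label{lem:double}
Consider a sequence of legal moves starting at $(j_0;a_0,b_0)$, where
$j_0 < m$ and $b_0 \leq j_0a_0$. Every position of level less than $m$ in the
sequence is active. If the sequence reaches level $m$, then it has at least
$(2^{m-j_0} - 1)a_0$ moves \textup{(P)}.
\end{lemma}

\begin{proof}
Let $(j;a_*,b_*)$ be the first position of level $j$, and assume that
$b_* \leq ja_*$. Its gap is at least $a_*$. The integer $a$ never decreases.
A move (P) does not change the gap, and a legal move (L) leaves a gap of at
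least $2a/3$. Therefore
$$
\delta \ \geq \ 2a_*/3 \ > \ 0
$$
at every position of level $j$. The level changes only by a move (C). At that
moment $\delta \leq a/3$, so that $a \geq 2a_*$. Moreover $b < (j+1)a$, so our
assumption holds again at level $j+1$.

By induction, the gap is always positive, and $a \geq 2^{m-j_0}a_0$ when level
$m$ is reached. Only the moves (P) change $a$, and each adds $1$ to it.
\end{proof}

\subsection{The principle}
In this subsection, ``admissible'' means either equimultiple or normally flat.

\begin{hypotheses}\label{hyp}
Certain local rings are declared to be \emph{in position} $(j;a,b)$. Whenever
$\cO$ is in an active position, the following hold.
\begin{enumerate}
\item $\cO$ is not regular.
\item The blowing-up of $\Spec \cO$ with any nonempty regular admissible centre
has a point whose local ring is in a position obtained from that of $\cO$ by a
legal move.
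\end{enumerate}
\end{hypotheses}

\begin{theorem}\label{thm:principle}
Assume Hypotheses \textup{\ref{hyp}}. Suppose that a local ring of a variety
$X$ is in position $(j;1,0)$, where $j < m$. Then every resolution of $X$ with
admissible centres has length at least $2^{m-j}$.
\end{theorem}

\begin{proof}
Given \eqref{eq:seq}, we choose points $o_k \in X_k$, starting from the given
point and stopping at level $m$. If $o_k \notin C_k$, then $o_{k+1}$ is the
point over $o_k$, which has the same local ring. If $o_k \in C_k$, we choose
$o_{k+1}$ by (2). This is possible because the positions remain active, by
Lemma \ref{lem:double}. Since $X_r$ is regular, (1) shows that level $m$ is
reached. There are then at least $2^{m-j} - 1$ moves (P) and at least one
move (C).
\end{proof}

\begin{remark}
The proof uses each centre only in a neighbourhood of $o_k$. The same bound
therefore holds for the longest branch of a resolution by local blowings-up,
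in which the centres are chosen independently on the members of a Zariski open
covering at each step.
\end{remark}

\section{Worked example}

Substitute \eqref{eq:xy} in $G_m$, where $m \geq 3$, and remove the monomial
factors. We obtain a product of binomials, one for each ideal $\fa_i$. In the
position $(1;3,4)$, the factors with $i = 4$ and $i = 5$ are
\begin{equation}\label{eq:pair}
\eta^3 + \xi, \qquad \eta^3 + \xi^2\zeta^3 .
\end{equation}
The second factor has order $3$ precisely on the axis $\eta = \zeta = 0$, and
the first does not vanish on this axis. So we have to blow up the origin. The
same happens twice more. In the position $(1;6,10)$ the two factors have become
$$
\eta^3\zeta^6 + \xi, \qquad \eta^3 + \xi^2 ,
$$
and the move (C) is now legal. It can be followed by four moves (L), which lead
to the position $(2;6,14)$. The first two factors are now units, but those with
$i = 7$ and $i = 8$ are
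$$
\eta^3 + \xi, \qquad \eta^3 + \xi^2\zeta^6 .
$$
This is \eqref{eq:pair} with the exponent of $\zeta$ doubled. Six blowings-up of
points are needed at this level, twelve at the next, and so on. Other legal moves
could have been chosen along the way, but Lemma \ref{lem:double} shows that no
choice avoids the doubling.

\section{Equimultiple centres}

\subsection{Suspensions of plane curves}
Newton polygons and polyhedra are taken at the origin. Thus the polyhedron of a
polynomial is the convex hull of its exponents, plus the positive orthant. It
determines the order at the origin and the order along each axis. The polyhedron
of a product is the sum of the polyhedra of the factors.

\begin{proposition}\label{prop:susp}
Let $W \supset W_m$ be a finite set of positive integers, and let
$D := \sum_{i \in W} i$. Suppose that $G \in \IK[x,y]$ has the same Newton
polygon as $\prod_{i \in W}(y^3 + x^i)$. Let $d > 2D$ be nonzero in $\IK$. Then
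the surface $X$ defined by $f := G(x,y) + t^d$ satisfies $\Leq(X) \geq 2^{m-1}$.
\end{proposition}

\begin{proof}
Each compact edge of the Newton polygon of $G$ has height $3$ in the direction of
$y$. The monomial $x^D$ occurs in $G$, and neither $x$ nor $y$ divides $G$. The
order of $f$ at the origin is $\mu := \sum_{i\in W} \min(i,3)$, and
$3 < \mu \leq D$. The surface $X$ is smooth where $t \neq 0$; in particular, it
is reduced.
\smallskip

\emph{Step 1. The first centre.} An equimultiple centre through the origin lies
in the plane $t = 0$. Suppose that it is a curve $g(x,y) = 0$, with $g$
irreducible. Then $g^\mu$ divides $G$. The polygon of $g$ has a compact edge, so
that of $G$ has an edge of height at least $\mu$, which is impossible. Hence the
first centre to contain the origin coincides with this point locally. One chart
of its blowing-up is
\begin{equation}\label{eq:first}
x = \xi\zeta, \qquad y = \xi\eta, \qquad t = \xi .
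\end{equation}

\emph{Step 2. Positions.} We use the position $(1;1,0)$, and the positions with
$j, b \geq 1$ and $a \geq 2$. For each of them, substitute \eqref{eq:xy} and
$$
t \ = \ \xi\zeta^{a-1}
$$
in $f$, and divide by the greatest monomial factor. Call the result $f'$. We say
that the local ring of $\{f' = 0\}$ at the origin is in position $(j;a,b)$.

The position $(1;1,0)$ is the chart \eqref{eq:first}. The formula for $t$ is
compatible with the three moves, so a move takes $f'$, by strict transform, to
the polynomial of the new position. The substitution is injective on monomials,
and it is an open immersion where $t \neq 0$.

If $a \geq 2$, then $t^d$ is divisible by $\xi\zeta\, x^D$, because $d > 2D$. So
$f'$ has the same Newton polyhedron as $\prod_{i \in W} \fa_i$. Therefore
\begin{equation}\label{eq:sum}
\ord_0 f' = \sum_{i \in W} \ord_0 \fa_i, \qquad
\ord_\Lambda f' = \sum_{i \in W} \ord_\Lambda \fa_i
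\end{equation}
for every axis $\Lambda$.

In the position $(1;1,0)$, the first sum equals $\mu$, and $t^d$ contributes to
$f'$ the term $\xi^{d-\mu}$, where $d - \mu > \mu$. So \eqref{eq:sum} still holds
for the origin and for the two axes in the plane $\xi = 0$. The third axis does
not lie in $\{f' = 0\}$.

In an active position, \eqref{eq:last} and \eqref{eq:sum} give
$\ord_0 f' \geq 6$. This proves Hypothesis \ref{hyp}(1).
\smallskip

\emph{Step 3. At a point $\gamma$ outside the axes, closed or not, $f'$ has order
at most $3$.} If $t(\gamma) \neq 0$, the order is at most $1$. Otherwise $\gamma$
lies in the plane $\xi = 0$, or else $a \geq 2$ and $\gamma$ lies in the plane
$\zeta = 0$.

The restriction of $f'$ to this plane comes from the terms of $G$ of least weight,
where $(x,y)$ has weights $(1,j)$ or $(a,b)$, respectively. These weights are
positive, so the terms belong to a vertex or a compact edge of the polygon. Up to
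a monomial factor, which is invertible at $\gamma$, the restriction is therefore a
monic polynomial in $\eta$ of degree at most $3$. Its order at $\gamma$ is at most
$3$, and so is that of $f'$.
\smallskip

\emph{Step 4. Conclusion.} In an active position, an equimultiple centre through
the origin is locally the origin or an axis $\Lambda$, by Step 3. In the second
case the two sums in \eqref{eq:sum} are equal. Since
$\ord_\Lambda \fa_i \leq \ord_0 \fa_i$, they are equal term by term. By Lemma
\ref{lem:legal}, $\Lambda$ is the centre of a legal move.

In the position $(1;1,0)$, the move (C) is not legal and the centre of (L) is not
in the surface. So the next position is $(1;2,2)$, and all later positions are
among those of Step 2. This proves Hypothesis \ref{hyp}(2). We now apply Theorem
\ref{thm:principle}, with $j = 1$, to the part of the resolution that follows
Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:surface}}]
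Apply Proposition \ref{prop:susp} with $W = W_m$ and $G = G_m$. Here
$$
D \ = \ \sum_{k=0}^m (6k+3) \ = \ 3(m+1)^2 ,
$$
and $\deg G_m = D + 3 < d$. The factors of $G_m$ are distinct and geometrically
irreducible. Hence the curve $G_m = 0$ has finitely many singular points, and so
does $X$.
\end{proof}

\subsection{Surfaces defined by quadrics}
We need a polynomial $G$ that can be computed in few steps, but whose Newton
polygon has many edges.

\begin{proof}[Proof of Theorem \textup{\ref{thm:quadrics}}]
Define $U_k, V_k \in \IK[x,Y]$ by $U_0 := Y$, $V_0 := 1$ and
$$
U_k := U_{k-1}^2 + x^{c_k}V_{k-1}^2, \qquad V_k := U_{k-1}V_{k-1}, \qquad
c_k := 2^{n-k+1} + 1,
$$
for $k = 1,\ldots,n$. Then $H := U_n + xV_n$ is monic of degree $2^n$ in $Y$. We
also have $U_k/V_k = \varphi_k(U_{k-1}/V_{k-1})$, where
$\varphi_k(Y) := Y + x^{c_k}/Y$.

We work in an algebraic closure of $\IK((x))$, with the valuation for which $x$ has
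value $1$. Suppose that $\rho$ has value $i$, where $1 \leq i \leq 2^{n-k}$. Since
$2i < c_k$, the two roots of $Y^2 - \rho Y + x^{c_k}$ have values $i$ and
$c_k - i$. These roots are the preimages of $\rho$ under $\varphi_k$.

Start with $\rho = -x$, and take preimages under $\varphi_n, \ldots, \varphi_1$ in
turn. We obtain roots of $H$ with values $1, 2, \ldots, 2^n$, and these are all of
its roots. So $G(x,y) := H(x,y^3)$ has the Newton polygon required in Proposition
\ref{prop:susp}, with $W = \{1,\ldots,2^n\}$.

Here $2D = 4^n + 2^n$, so we can take $d = 2^{2n+1}$ or $2^{2n+1}+1$. With
$m = \lfloor (2^n-2)/3 \rfloor$, the proposition gives the stated bound for the
surface $G + t^d = 0$.

By repeated squaring, $G + t^d$ is computed from $x,y,t$ in $O(n)$ additions and
multiplications. Introduce one variable and one equation for each operation. These
equations have degree at most $2$ and define a closed embedding of $\IA^3$. The
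surface is cut out on its image by the last variable.
\end{proof}

\subsection{Proof of Example \ref{ex:gap}}\label{ss:gap}
A centre is equimultiple for a product only if it is equimultiple for each factor.
Hence the only equimultiple centre for $t\,G_m$ through the origin is the origin.
The strict transform of the plane $t = 0$ does not meet the chart
\eqref{eq:first}. In this chart we have the product of binomials of Section 3, in
position $(1;1,0)$.

In an active position, the binomial with $i = 3m+1$ has order $3$ at the origin, by
\eqref{eq:last}. It is smooth outside the axes, since $3 \nmid i - 3j$. So an
equimultiple centre is the origin or an axis, and Lemma \ref{lem:legal} gives
Hypotheses \ref{hyp}. By Theorem \ref{thm:principle}, $\Leq(X) \geq 2^{m-1}$.

On the other hand, consider the toric blowings-up of the $(x,y)$-plane that
introduce the rays
$$
(1,k+1), \quad (2,2k+1), \quad (3,3k+1), \quad (3,3k+2),
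$$
in this order, for $k = 0,\ldots,m$. These are $4m+4$ blowings-up of points over
the origin. Afterwards the curve $y^3 + x^i = 0$ meets only the exceptional divisor
of the ray $(3,i)$, and it meets this divisor transversally. The product of this
sequence with the $t$-axis therefore transforms $t\,G_m$ to normal crossings over a
neighbourhood of the $t$-axis. One more blowing-up, with centre the disjoint curves
in which the plane $t = 0$ meets the other components, makes the strict transform
smooth there.

The curves $y^3 + x^i = 0$ also meet at finitely many points of the torus. So the
surface $X$ of Example \ref{ex:gap} is to be taken in the neighbourhood of the
$t$-axis obtained by removing the lines over these points. This does not affect the
lower bound, whose proof is local at the origin. \qed

\section{Normally flat centres}

In Section 4, each ideal $\fa_i$ adds to the multiplicity, so their number is limited
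by the degree of the variety. Normal flatness can detect far more of them. We will
place doubly exponentially many in the graded pieces of an ideal with few generators
of low degree.

For a module $M$ and an ideal $\fp$, we write
$\gr_\fp M := \bigoplus_k \fp^kM/\fp^{k+1}M$. Embedding dimension is denoted by
$\edim$.

\subsection{A variety attached to an ideal}
Let $R$ be a polynomial ring over $\IK$, and let $\fm$ be the ideal of the origin.
Given an ideal $J \subset \fm$ and an element $g \in R$, set
$$
B \ = \ B(J,g) \ := \ R \oplus J\tau \ \subset \ R[\tau]/(\tau^2 - \tau - g).
$$
This is a finite $R$-algebra. If $\fp \supset J$ is a prime ideal of $R$, then
$P = \fp \oplus J\tau$ is the only prime ideal of $B$ over $\fp$. We have
$B/P = R/\fp$, and
\begin{equation}\label{eq:powers}
P^k \ = \ \fp^k \oplus \fp^{k-1}J\tau, \qquad k \geq 1 .
\end{equation}
Let $o \in \Spec B$ denote the point over the origin.

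\begin{lemma}\label{lem:B}
Suppose that the least number of generators of $J_\fm$ is $r \geq 2$. Then $B$ is not
regular at $o$. Let $P \subset B$ be a prime ideal defining a centre through $o$ that
is regular and normally flat at $o$, and let $\fp := P \cap R$. Then:
\begin{enumerate}
\item $J \subset \fp$, and $J_\fp$ cannot be generated by fewer than $r$ elements.
\item $\gr_\fp J$ is flat over $R/\fp$ at the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:powers}, $\edim B_o = \dim R + r$, so $B_o$ is not regular. Since $P/P^2$
is free over $B/P$ at $o$, the ideal $PB_o$ is generated by $\edim B_P$ elements. Since
$B/P$ is regular at $o$, it follows that
$$
\edim B_o \ \leq \ \edim B_P + \dim R/\fp .
$$
Hence $\edim B_P \geq \hgt \fp + r$.

If $J \not\subset \fp$, then $B_P$ is a local ring of the hypersurface
$\tau^2 - \tau = g$, and $\edim B_P \leq \hgt \fp + 1$. So $J \subset \fp$. By
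\eqref{eq:powers}, $\edim B_P - \hgt\fp$ is then the least number of generators of
$J_\fp$. This proves (1). Formula \eqref{eq:powers} also shows that $\gr_\fp J$ is a
direct summand of $\gr_P B$, which proves (2).
\end{proof}

\subsection{Normal flatness of the ideals $\fa_i$}

\begin{lemma}\label{lem:flat}
Fix an active position. Let $\fq \subset A$ be a prime ideal contained in
$(\xi,\eta,\zeta)$. Suppose that $\gr_\fq \fa_i$ is flat over $A/\fq$ at the origin,
for all $i \in W_m$. Then $\fq$ is the ideal of the centre of a legal move.
\end{lemma}

\begin{proof}
Take $i = 3m+1$. By \eqref{eq:last}, $\fa_i/\fq\fa_i$ is free of rank $2$ at the origin.
So $\fa_i$ is not principal at $\fq$, and $\fa_i \subset \fq$. Thus $\fq$ defines either
the origin or an axis $\Lambda$. In the second case it suffices, by Lemma
\ref{lem:legal}, to show that $\ord_\Lambda \fa_i = \ord_0 \fa_i$ for all $i \in W_m$.

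Suppose that $k := \ord_\Lambda \fa_i < \ord_0 \fa_i$. Let $\omega$ be the coordinate
that does not vanish on $\Lambda$. Any monomial generator of $\fa_i$ of order $k$ along
$\Lambda$ is divisible by $\omega$. The two generators are coprime, so we can write
$$
\fa_i \ = \ (\omega^p\alpha,\ \beta), \qquad p \geq 1, \quad
\ord_\Lambda \alpha = k < \ord_\Lambda \beta ,
$$
where $\alpha$ and $\beta$ are monomials not involving $\omega$.

Now $\alpha\beta \in \fq^k\fa_i$, and $\omega^p\alpha\beta \in \fq^{k+1}\fa_i$. But
$\alpha\beta$ is not in the monomial ideal $\fq^{k+1}\fa_i$, even after localization at
the origin, because $\omega \nmid \alpha\beta$ and $\alpha \notin \fq^{k+1}$. So
$\gr_\fq \fa_i$ has $\omega$-torsion at the origin, contrary to flatness.
\end{proof}

\subsection{An ideal that contains every level}\label{ss:ideal}
We start from the following data. Let $T$ be a polynomial ring over $\IK$, and let $u$ be
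one of its variables. Let $Q \subset T$ be an ideal generated by linearly independent
forms $q_1,\ldots,q_s$ of the same degree $e \geq 2$. We assume that there are a form
$h \in T$ and an integer $N \geq 3m+2$ such that
\begin{equation}\label{eq:torsion}
u^N h \in Q, \qquad u^{N-1}h \notin Q .
\end{equation}

Let $w$ denote the list of variables of $T$, together with four new variables
$v_1,\ldots,v_4$. Set $R := A[w]$, graded by the degree in $w$. Given a position, define
$x, y \in A$ by \eqref{eq:xy}. Let $I = I(j;a,b) \subset R$ be the ideal generated by
\begin{equation}\label{eq:gens}
q_1,\ldots,q_s, \qquad v_3^{e-2}(uv_1 - xv_2^2), \qquad v_3^e\,y^3, \qquad
v_4^{e-1}w_k \ \text{ (all } k) .
\end{equation}
We denote these generators by $f_1,\ldots,f_r$. They are forms of degree $e$ in $w$, and
they are linearly independent over $A$. So the least number of generators of $I_\fm$ is
$r$. The last group of generators will force the centres into the subspace $w = 0$. The
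others produce the ideals $\fa_i$.

\begin{lemma}\label{lem:summand}
Let $1 \leq i \leq N$. Then, for some $l \geq e$, the $A$-module $(R/I)_l$ has a direct
summand isomorphic to $A/(x^i,y^3)$.
\end{lemma}

\begin{proof}
We first show that the graded $\IK[u]$-module $M := T/Q$ has a direct summand isomorphic,
up to a shift, to $\IK[u]/(u^{N'})$, where $N' \geq N$. Write $u^{N-1}h = u^{N'-1}h'$ in
$M$, with $h'$ homogeneous and $N'$ as large as possible. This element is killed by $u$
and does not belong to $u^{N'}M$. Choose a linear functional $\lambda$ on $M$ that takes
the value $1$ on it and vanishes on $u^{N'}M$. For homogeneous $z \in M$ of degree
$\deg h' + k$, set
$$
\pi(z) \ := \ \lambda(u^{N'-1-k}z)\,u^kh' \quad \text{if } 0 \leq k < N',
$$
and $\pi(z) := 0$ otherwise. Then $\pi$ is a graded $\IK[u]$-linear retraction of $M$
onto $\IK[u]h'$, as required.

The ideal $I$ is homogeneous in each of $v_3$ and $v_4$. The part of $R/I$ of degree $e$
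in $v_3$ and degree $0$ in $v_4$ is isomorphic to
$$
M \otimes_{\IK[u]} A[u,v_1,v_2]/(uv_1 - xv_2^2,\ y^3).
$$
It therefore has a graded direct summand
$$
E \ := \ A[u,v_1,v_2]/(u^{N'},\ uv_1 - xv_2^2,\ y^3).
$$

Give $u, v_1, v_2$ the bidegrees $(1,0)$, $(-1,2)$, $(0,1)$. This refines the grading of
$E$. The monomials of bidegree $(N'-i,\,2i)$ are
$$
z_k \ := \ u^{N'-i+k}\,v_1^k\,v_2^{2i-2k}, \qquad k = 0,\ldots,i .
$$
The relations among them are generated by $z_{k+1} = xz_k$ (for $k < i$), $z_i = 0$ and
$y^3z_k = 0$. So this part of $E$ is $Az_0 \cong A/(x^i,y^3)$.
\end{proof}

\begin{proposition}\label{prop:nf}
Let $X := \Spec B(I(0;1,0),\,v_4)$. Then $\Lnf(X) \geq 2^m$.
\end{proposition}

\begin{proof}
We say that a local ring is in position $(j;a,b)$ if it is the local ring at $o$ of
$B(\nu I, g)$, where $I = I(j;a,b)$, $\nu \in A$ is a monomial and $g \in R$. By Theorem
\ref{thm:principle}, it suffices to verify Hypotheses \ref{hyp}. The $R$-modules
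$J := \nu I$ and $I$ are isomorphic, so Hypothesis (1) follows from Lemma \ref{lem:B}.

Consider a regular normally flat centre through $o$, in an active position. Let $P$ and
$\fp$ be as in Lemma \ref{lem:B}. If some variable $w_k$ is not in $\fp$, then in $R_\fp$
all the generators in the last group of \eqref{eq:gens} are multiples of $v_4^{e-1}w_k$.
This contradicts Lemma \ref{lem:B}(1). Hence
$$
\fp \ = \ \fq R + (w),
$$
where $\fq \subset A$ is prime and $A/\fq$ is regular at the origin.

Since $I$ is generated in degree $e$, the part of degree $l$ of $\fp^kI$ is
$\fq^{\max(k-l+e,\,0)}I_l$. Therefore
$$
\gr_\fp I \ \cong \ \bigoplus_{l \geq e} \gr_\fq I_l
$$
as modules over $A/\fq$. By Lemma \ref{lem:B}(2), each $\gr_\fq I_l$ is flat over $A/\fq$
at the origin. So is $\gr_\fq A$, because $A/\fq$ is regular there.

Let $i \in W_m$, and choose $l$ by Lemma \ref{lem:summand}. Compare the two exact
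sequences
\begin{gather*}
0 \to I_l \to R_l \to (R/I)_l \to 0, \\
0 \to (x^i,y^3) \to A \to A/(x^i,y^3) \to 0 ,
\end{gather*}
whose middle terms are free. By Schanuel's lemma, $\fa_i \cong (x^i,y^3)$ is a direct
summand of $I_l \oplus F$, for some free $A$-module $F$. Hence $\gr_\fq \fa_i$ is flat
over $A/\fq$ at the origin. By Lemma \ref{lem:flat}, $\fq$ defines the centre of a legal
move.

Let $\varepsilon := \zeta$ if this move is (P) or (L), and $\varepsilon := \xi$ if it is
(C). The ring $R' := R[\fp/\varepsilon]$ is again a polynomial ring. The inclusion
$R \subset R'$ is given by the substitution of Definitions \ref{def:moves}, together with
$w \mapsto \varepsilon w$. The generators \eqref{eq:gens} are homogeneous of degree $e$,
so $IR' = \varepsilon^eI'$, where $I'$ is the ideal of the new position. The
corresponding chart of the blowing-up of $\Spec B$ has coordinate ring
$$
B[P/\varepsilon] \ = \ R' \oplus \varepsilon^{-1}JR'\,\tau
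\ = \ B(\nu\varepsilon^{e-1}I',\ g).
$$
Its local ring at $o$ is in the new position. This proves Hypothesis (2).
\end{proof}

\begin{remark}\label{rem:eqs}
The ring $R[\tau]/(\tau^2 - \tau - v_4)$ is a polynomial ring, and it is finite and
birational over $B(I,v_4)$. So the variety $X$ of Proposition \ref{prop:nf} is
irreducible, and its normalization is an affine space.

The functions $t_k := f_k\tau$ embed $X$ in $\Spec R \times \IA^r$ as the zero set of
$$
f_kt_l - f_lt_k, \qquad t_k^2 - f_kt_k - v_4f_k^2 \qquad (1 \leq k,l \leq r).
$$
Indeed, where all $f_k$ vanish, these equations say that all $t_k$ vanish. Where
$f_k \neq 0$, they say that $\tau := t_k/f_k$ satisfies $\tau^2 - \tau = v_4$ and that
$t_l = f_l\tau$ for all $l$.

In the position $(0;1,0)$ we have $x = \xi\zeta$ and $y = \eta$. So the total degree of
each $f_k$ is at most $e+3$, and that of the equations is at most $2e+7$.
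\end{remark}

\begin{example}
Take $T = \IK[u]$, $Q = (u^N)$ and $h = 1$, where $N \geq 8$. We obtain an irreducible
variety of dimension $8$ in $\IA^{16}$, which is the zero set of polynomials of degree at
most $2N+7$, and for which $\Lnf(X) \geq 2^{\lfloor (N-2)/3 \rfloor}$.
\end{example}

\subsection{Proof of Theorem \ref{thm:triple}}
We use the following result of Mayr and Meyer \cite[Lemmas 6 and 8]{MM}; see also
\cite{BS}.

\begin{theorem}[Mayr and Meyer]\label{thm:MM}
Let $N = 2^{2^n}$. There is a presentation of a commutative monoid by $O(n)$ generators
and $O(n)$ relations between monomials of degree at most $5$, with four distinct
generators $\mathsf S, \mathsf F, \mathsf C, \mathsf B$, such that:
\begin{enumerate}
\item $\mathsf{SC}$ is congruent to $\mathsf{FCB}^N$.
\item These two are the only monomials congruent to $\mathsf{SC}$ that contain
$\mathsf S$ or $\mathsf F$.
\end{enumerate}
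\end{theorem}

In the polynomial ring over $\IK$ on these generators, let $Q_0$ be the ideal generated by
the binomials of the relations and by $\mathsf{SC}$. A monomial belongs to $Q_0$ if and
only if it is congruent to a multiple of $\mathsf{SC}$. Thus $\mathsf{FCB}^N \in Q_0$.

Suppose that $\mathsf{FCB}^{N-1}$ were congruent to $\mathsf{SC}\gamma$, for some monomial
$\gamma$. Multiplying by $\mathsf B$, we would find that $\mathsf{SC}$ is congruent to
$\mathsf{SCB}\gamma$, contrary to (2). Hence $\mathsf{FCB}^{N-1} \notin Q_0$.

Let $T$ be obtained by adjoining one more variable $z$. Multiply the terms of each
generator of $Q_0$ by powers of $z$ to get a form of degree exactly $5$, and let $Q$ be the
ideal generated by these forms. Homogenizing an expression for $\mathsf{FCB}^N$ in terms of
the generators of $Q_0$, we get $z^L\mathsf{FCB}^N \in Q$ for some $L$. Setting $z = 1$, we
see that $z^L\mathsf{FCB}^{N-1} \notin Q$.

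So \eqref{eq:torsion} holds with $u = \mathsf B$ and $h = z^L\mathsf{FC}$. After discarding
linearly dependent generators, we have the data of \S\ref{ss:ideal}, with $e = 5$ and
$m = (N-4)/3$. Here $m$ is an integer, since $N \equiv 1 \pmod 3$.

By Proposition \ref{prop:nf}, the resulting variety satisfies $\Lnf(X) \geq 2^{(N-4)/3}$.
By Remark \ref{rem:eqs}, it is irreducible, its normalization is an affine space, and it is
the zero set of polynomials of degree at most $17$ in $O(n)$ variables. \qed

\end{document}
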